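\documentclass{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}\newcommand{\cT}{\mathcal T}\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}\newcommand{\cX}{\mathcal X}
\newcommand{\bS}{\mathbb S}\newcommand{\bZ}{\mathbb Z}
\newcommand{\Db}{D^b}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rep}{rep}\DeclareMathOperator{\coh}{coh}\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\soc}{soc}\DeclareMathOperator{\add}{add}\DeclareMathOperator{\md}{mod}
\newcommand{\Homb}{\Hom^\bullet}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
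\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{observation}[lemma]{Observation}

\title{The Classification of Hereditary Categories with Serre Duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the Ext-finite hereditary abelian categories with Serre duality over an algebraically closed field, up to derived equivalence and without further hypotheses. A connected one is derived equivalent to the category of finitely presented representations of a thread quiver, to a tube or a big tube, or to the category of coherent sheaves on a smooth projective curve with finitely many, possibly infinite, weights.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
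\tableofcontents

\section{Introduction}

Let $k$ be an algebraically closed field; all categories in this paper are $k$-linear. There are three classical sources of Ext-finite hereditary abelian categories with Serre duality: representations of finite acyclic quivers, nilpotent representations of cyclic quivers (tubes), and coherent sheaves on weighted projective curves.

Each of these has an infinite version, obtained by subdividing infinitely often. Subdividing the arrows of a possibly infinite quiver leads to the \emph{thread quivers} of Berg and van Roosmalen \cite{BvR1}. Subdividing a tube leads to a \emph{big tube} \cite{vR3}. Subdividing finitely many tubes on a curve leads to a curve with \emph{infinite weights} (Definition \ref{def:curve}).

Our main result says that there are no other examples. Its proof is completed in Section \ref{sec:thread}.

\begin{maintheorem}\label{thm:A}
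A connected Ext-finite hereditary abelian category with Serre duality is derived equivalent to one of the following:
\begin{enumerate}
\item the category $\rep Q$ of finitely presented representations of a strongly locally finite thread quiver,
\item a tube or a big tube,
\item the category of coherent sheaves on a weighted projective curve with possibly infinite weights.
\end{enumerate}
\end{maintheorem}

The classification of hereditary categories has so far proceeded by imposing an additional condition. Happel treated the categories with a tilting object \cite{Ha}, and Reiten and Van den Bergh the noetherian ones with Serre duality \cite{RV}. Ringel then showed that the noetherian categories do not exhaust the derived equivalence classes \cite{Ri}. Following a suggestion of Reiten \cite{Re}, Berg and van Roosmalen classified the categories with enough projectives \cite{BvR1} and those generated by preprojectives \cite{BvR2}. Van Roosmalen classified the directed, the uniserial and the numerically finite categories, as well as those without exceptional objects \cite{vR1,vR3,vR4}. Theorem \ref{thm:A} removes the additional conditions. Several of these results, listed in Theorem \ref{thm:known}, are used in its proof.

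The proof has two halves. In Sections \ref{sec:exc} and \ref{sec:curves} we show that a category which is not of type (2) or (3) is a directed union of derived categories of finite quivers. The second half identifies these unions.

\begin{maintheorem}\label{thm:B}
Let $\cA$ be a connected Ext-finite hereditary abelian category with Serre duality. If $\Db\cA$ is a directed union of derived categories of finite wild quivers, then $\cA$ is derived equivalent to $\rep Q$ for a strongly locally finite thread quiver $Q$.
\end{maintheorem}

The difficulty is that an object which is preprojective for one quiver in the union is usually regular for a larger one. Thus nothing guarantees that a single projective object survives in the limit. We will look for branch points of the Auslander--Reiten quiver, called \emph{nodes}. The key step (Theorem \ref{thm:node}) shows that they exist. It uses \cite{BvR2} to bound the number of negative directions of the Euler form, and shows in the appendix that this bound forces long $\tau$-orbits of orthogonal objects to run along threads. The nodes then become the branch vertices of $Q$.

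Some ideas in the proof are taken from earlier work. Lemma \ref{lem:cut} is a form of Mukai's lemma \cite{Mu}. Projective objects in perpendicular categories were exploited by Happel and Reiten \cite{HRe,Ha}. Studying a map $X\to\tau X$ for an object with minimal $\dim\Ext^1(X,X)$ is the method of \cite[Theorem 2]{vR4}, which we adapt to the presence of exceptional objects. Light cone distances come from \cite{BvR2}.

\section{Preliminaries}

\subsection{Notations and conventions}
Throughout, $\cA$ is an essentially small Ext-finite hereditary abelian category with Serre duality, and $\cD=\Db\cA$. The Serre functor is $\bS=\tau[1]$, so $\Ext^1(X,Y)\cong\Hom(Y,\tau X)^*$. We use constantly that $\Ext^1$ is right exact in both variables. We write $\chi$ for the Euler form and
\[\Homb(X,Y)=\bigoplus_n\Hom(X,Y[n]),\qquad g(Y)=\dim\Ext^1(Y,Y).\]
An object $Y\in\cA$ is \emph{rigid} if $g(Y)=0$. An indecomposable rigid object is \emph{exceptional}; its endomorphism ring is $k$ \cite{HR}. Two objects are \emph{orthogonal} if $\Homb$ vanishes in both directions. For a class $\cX$ we write $\langle\cX\rangle$ for the thick subcategory it generates, and $\cX^\perp$, ${}^\perp\cX$ for its perpendicular categories with respect to $\Homb$. Connected direct factors are called \emph{blocks}.

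A thick subcategory $\cC$ is the derived category of $\cA\cap\cC$, and we often use one symbol for both. It inherits Serre duality if it is admissible or $\tau$-invariant. If it is both, it is a direct factor.

We call $\cC$ a \emph{quiver category} if $\cC\cong\Db\md kQ$ for a finite connected acyclic quiver $Q$. We call $\cC$ an \emph{exceptional subcategory} if it is generated by a finite exceptional sequence or, equivalently, by a rigid object of $\cA$. An exceptional subcategory of a quiver category is a product of quiver categories. Exceptional subcategories and derived categories of weighted curves are saturated, so they are admissible wherever they occur \cite{RV}.

\subsection{Paths and hearts}
The following is taken from \cite[Sections 3 and 4]{BvR2}. A \emph{path} is a sequence of nonzero maps between indecomposables. An indecomposable is \emph{directing} if it lies on no nontrivial cycle, and $\cD$ is \emph{directed} if all its indecomposables are directing. The \emph{light cone distance}
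\[d(X,Y)=\inf\{n\in\bZ\mid\text{there is a path from $X$ to $\tau^{-n}Y$}\}\]
satisfies the triangle inequality. If $d(X,Y)=0$, then $\Hom(X,Y)\ne0$. If $X$ is not directing, then $d(X,X)=-\infty$.

A \emph{heart} will always mean the heart of a bounded split $t$-structure. It is hereditary and derived equivalent to $\cA$. If $\cD$ is connected, every proper nonempty class of indecomposables closed under successors and under $[1]$ is the aisle of such a $t$-structure. We use two cases. The successors of a non-directing object give a $\tau$-invariant heart. A set of indecomposables is \emph{compatible} if $d(X,Y)\ge0$ for all its members $X,Y$; its successors then give a heart in which it is projective.

\subsection{Perpendicular categories}
Let $\cC\subseteq\cD$ be admissible. If $X\in\cC$ is indecomposable and $\tau X\in\cC$, then the Auslander--Reiten triangle ending in $X$ is the same in $\cC$ as in $\cD$. We call $X$ \emph{interior} to $\cC$ if $\tau X,\tau^{-1}X\in\cC$.

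Let $E\in\cA$ be exceptional, with Auslander--Reiten triangle $\tau E\to M\to E$. The embedding of $E^\perp={}^\perp(\tau E)$ has a left adjoint $L$ and a right adjoint $R$. Writing $\tau'$ for the translation of $E^\perp$, we have $RE\cong L\tau E\cong M$ and $R\tau\cong\tau'L$. Applying $R$ to the triangle $\Homb(E,Y)\otimes E\to Y\to LY$ gives a triangle
\begin{equation}\label{eq:RL}
\Homb(E,Y)\otimes M\longrightarrow RY\longrightarrow LY .
\end{equation}
An object of $\cA\cap E^\perp$ which embeds in some $E^n$ is projective in $\cA\cap E^\perp$, by right exactness of $\Ext^1$. Dually, one which is a quotient of some $\tau E^n$ is injective there.

\subsection{Known classifications}
\begin{theorem}\label{thm:known}
Let $\cD$ be connected.
\begin{enumerate}
\item \cite{Ha} If $\cD$ is generated by an exceptional sequence, it is a quiver category or the derived category of a weighted projective line.
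\item \cite{vR4} If $K_0(\cD)/\rad\chi$ has finite rank, then $\cD$ is a quiver category, or the derived category of a tube or of a weighted curve.
\item \cite{vR4} If $\cD$ has no exceptional objects, it is the derived category of a homogeneous tube or of a smooth projective curve of positive genus.
\item \cite{vR3} If the subobjects of each indecomposable of $\cA$ form a chain, then $\cD$ is directed or $\cA$ is a tube or a big tube.
\item \cite{vR1}, \cite[Section 8]{BvR1} If $\cD$ is directed, it has a heart $\rep Q$.
\item \cite{BvR2} If the $\tau$-orbits of the projectives of some heart generate $\cD$, then $\cD$ has a heart $\rep Q$.
\end{enumerate}
Here and below, thread quivers are strongly locally finite.
\end{theorem}

The indecomposable projectives $P_a$ of $\rep Q$ are indexed by the vertices of $Q$ and the points on its thread arrows. Finitely many of them generate a product of quiver categories. For each object $Y$, the \emph{stalks} $\Homb(P_a,Y)$ have bounded dimension, and they vanish outside a finite set of vertices and thread arrows.

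A big tube is a directed union of tubes. Its indecomposables are uniserial, with simple top and simple socle, and $\tau^{-1}\rad J\cong J/\soc J$. A \emph{period} in a tube or big tube is an indecomposable containing each simple object exactly once. Shorter indecomposables are exceptional.

\subsection{Wild quivers}
We need the following standard facts about a wild quiver category (see \cite{Ke}).
\begin{itemize}
\item[(W1)] The directing objects form the \emph{transjective} components $\bZ Q[i]$. The \emph{regular} objects between two consecutive transjective components lie in components $\bZ A_\infty$, and any two of them lie on a common cycle. There are paths to them from all of the first transjective component, and from them to all of the second.
\item[(W2)] For $Y\neq0$, only finitely many transjective $Z$, up to shift, satisfy $\Homb(Z,Y)=0$ or $\Homb(Y,Z)=0$. Almost all preprojective modules are faithful.
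\item[(W3)] A heart is either the module category of a slice, or is $\tau$-invariant and contains a whole transjective component. By (W2), every heart therefore meets a proper exceptional subcategory in a module category.
\end{itemize}

\section{Exceptional objects}\label{sec:exc}

In this section $\cD$ is connected and $\cA$ is $\tau$-invariant. We describe the subcategory generated by the exceptional objects.

For $T,Y\in\cA$, let $t_TY$ be the image of $\Hom(T,Y)\otimes T\to Y$, and let $r_TY$ be the kernel of $Y\to\Hom(Y,T)^*\otimes T$.

\begin{lemma}\label{lem:cut}
Let $T$ be rigid. Then $\Hom(T,Y/t_TY)=0=\Hom(r_TY,T)$. Moreover,
\begin{enumerate}
\item $g(Y/t_TY)\le g(Y)$, strictly if some composition $T\to Y\to\tau Y$ is nonzero,
\item $g(r_TY)\le g(Y)$, strictly if some composition $Y\to\tau Y\to\tau T$ is nonzero.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $Y_1=t_TY$ and $Y_2=Y/Y_1$. As $\Ext^1(T,Y_1)=0$, we have $\Hom(T,Y_2)=0$ and hence $\Hom(Y_1,Y_2)=0$. So $\Ext^1(Y_2,Y_2)$ embeds in $\Ext^1(Y,Y_2)$, which is the cokernel of $\Ext^1(Y,Y_1)\to\Ext^1(Y,Y)$. This map is dual to the restriction $\Hom(Y,\tau Y)\to\Hom(Y_1,\tau Y)$. The other statements are dual.
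\end{proof}

For $E$ exceptional, put $Y^E=r_{\tau E}(Y/t_EY)$. This subquotient of $Y$ lies in $E^\perp$, and it is rigid if $Y$ is.

\begin{definition}
An exceptional object $E\in\cA$ is \emph{serial} if $\Ext^1(E,K)=0=\Ext^1(E/K,E)$ for every subobject $K$. Otherwise it is \emph{deep}.
\end{definition}

\begin{lemma}\label{lem:serial}
The subobjects of a serial object form a chain, and its nonzero subquotients are serial. Its proper nonzero subobjects have simple tops, and its proper nonzero quotients have simple socles.
\end{lemma}

\begin{proof}
Let $0\ne K\subsetneq E$. The two conditions give $\Hom(K,E)=k=\Hom(E,E/K)$, so $K$ and $E/K$ are indecomposable. They also show that $K$ lies in $\cA\cap E^\perp$, where it is projective. Let $K_1,K_2$ be incomparable. Then $K_1+K_2\neq E$, since $E/(K_1\cap K_2)$ is indecomposable. So $K_1\oplus K_2\to K_1+K_2$ splits, which is impossible as $\End(K_1+K_2)=k$.

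For $0\ne K'\subseteq K$, the group $\Ext^1(K,K')$ is a quotient of $\Ext^1(E,K')=0$. Also $\Ext^1(K/K',K)=0$, because $\Hom(K',K)=k$. So $K$ is serial. Being an indecomposable projective in a category with Serre duality, $K$ has a simple top in $\cA\cap E^\perp$ \cite{RV}, and this category contains all its subobjects. The statements on quotients are dual.
\end{proof}

For a deep object $E$, let $\cP$ consist of the objects of $\cA\cap E^\perp$ which embed in some $E^n$, and $\cI$ of those which are quotients of some $\tau E^n$.

\begin{lemma}\label{lem:deep}
We have $LK\in\cP$ for every $K\subseteq E$, and $M\in\langle\cP,\cI\rangle$.
\end{lemma}

\begin{proof}
Let $K\subsetneq E$ and $e=\dim\Ext^1(E,K)$. Then $LK$ is the universal extension of $E^e$ by $K$. Its pushout along $K\to E$ splits, so $LK\subseteq E^{e+1}$. The object $RK$ is the fibre of the universal map $K\to\tau E^e$, whose kernel lies in $\cP$ and whose cokernel lies in $\cI$. If $e\ne0$, then \eqref{eq:RL} gives $M\in\langle\cP,\cI\rangle$. If instead $\Ext^1(E/K,E)\neq0$, the dual argument applies to $\tau(E/K)$.
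\end{proof}

Let $\cN$ be the Serre subcategory of $\cA$ generated by the deep objects. It is $\tau$-invariant.

\begin{proposition}\label{prop:N}
Every finite subset of $\cN$ lies in an exceptional subcategory contained in $\cN$.
\end{proposition}

\begin{proof}
Every object of $\cN$ is a finite extension of subquotients of deep objects. So it suffices to treat a set $\{T,E,K\}$ where $T\in\cN$ is rigid, $E$ is deep and $K\subseteq E$.

The kernel of $\Hom(E,T)\otimes E\to T$ lies in $\cP$. The cokernel of the universal map $T/t_ET\to\tau E^e$ lies in $\cI$. Since $L\tau E=M$, Lemma \ref{lem:deep} gives $P\in\cP$ and $I\in\cI$ with $LT,LK\in\langle T^E,P,I\rangle$.

In $\cA\cap E^\perp$, the object $T^E$ is rigid, $P$ is projective and $I$ is injective. The universal extension $0\to P^n\to T'\to T^E\to0$ makes $T'\oplus P$ rigid. The dual construction with $I$ then gives a rigid $T''$ with $T^E,P,I\in\langle T''\rangle$. Now $\langle T'',E\rangle$ is as required.
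\end{proof}

\begin{proposition}\label{prop:orth}
An exceptional object $F\in\cA$ which does not lie in $\cN$ is orthogonal to $\cN$.
\end{proposition}

\begin{proof}
Such an $F$ is serial. We first show that it is orthogonal to all deep objects. If not, by duality we may assume $\Hom(E,F)\neq0$ with $E$ deep. The subquotient $F'=F^E$ differs from $F$ by objects of $\cN$, so $F'\notin\cN$. As $F$ is uniserial, $\Ext^1(F',t_EF)\ne0$, and hence $\Ext^1(F',E)\neq0$.Now $(F',E)$ is an exceptional pair, so $\Hom(F',E)=0$ \cite{HR}, and the universal extension $0\to E\to W\to F'^n\to0$ is exceptional. It contains $E$, so it is deep by Lemma \ref{lem:serial}. This contradicts $F'\notin\cN$.

By $\tau$-invariance it remains to show that $\Homb(K,F)=0$ whenever $K\subseteq E$ with $E$ deep. The group $\Ext^1(K,F)$ is a quotient of $\Ext^1(E,F)=0$. Suppose that $K\to F$ has image $N\ne0$. Then $F/N\notin\cN$, so $\Ext^1(F/N,E)=0$ by the first step.

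Lift the extension $F$ of $F/N$ by $N$ to an extension $W$ of $F/N$ by $K$. The inclusion $K\to E$ extends to $W\to E$. The kernel of this map embeds in $F$ and meets $N$ trivially, so it is zero because $F$ is uniserial. Thus $F$ is a subquotient of $E$, a contradiction.
\end{proof}

Let $\cU$ be the Serre subcategory generated by the exceptional objects outside $\cN$. Then $\cG=\cN\times\cU$ is a $\tau$-invariant Serre subcategory containing all rigid objects, and every exceptional object of $\cU$ is serial.

\begin{proposition}\label{prop:U}
Every finite subset of $\cU$ lies in an exact extension-closed subcategory which is a product of tubes and module categories of linearly oriented $A_n$-quivers. Hence each block of $\cU$ is directed, a tube or a big tube.
\end{proposition}

\begin{proof}
If a serial object has simple top $S$, then $S$ occurs in it only once and $\tau^{-1}S$ does not occur. Otherwise it would have a subquotient which is not exceptional.

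We claim that of two serial objects $F_1,F_2\in\cU$ with the same simple top $S$, one is a quotient of the other. Otherwise neither is simple, and the previous remark shows that $(F_1,F_2,S)$ is an exceptional sequence with $F_1,F_2$ orthogonal and $\Homb(F_i,S)=k$. The kernel of $F_1\oplus F_2\to S$ is a mutation of $S$, so it is exceptional. It contains $\rad F_1\oplus\rad F_2$, so it is not serial. This proves the claim. The dual claim holds for socles.

Next we show that a serial $F\in\cU$ has a simple socle. By Lemma \ref{lem:serial} we may assume that $F$ has a simple top $S$ and that $\rad F\neq0$. Then $\rad F$ has top $\tau S$, so $F^-=\tau^{-1}\rad F$ has top $S$. The class of $F$ is nonzero in $\Ext^1(S,\rad F)=\Hom(F^-,S)^*$, so the projection $F^-\to S$ does not lift to $F$. By the claim, $F^-$ is a proper quotient of $F$. It therefore has a simple socle, and so does $F$. Dually, $F$ has a simple top.

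Take finitely many serial objects, and let $\Omega$ consist of their tops and the translates $\tau(\soc F)$ of their socles. Cut each of them just above every factor lying in $\Omega$. Each piece $F$ has its top and $\tau(\soc F)$ in $\Omega$, and no other factor of $F$ lies in $\Omega$. Consequently every nonzero map between pieces is invertible. Also $\Ext^1(F,F')=\Hom(F',\tau F)^*$ is $k$ if the top of $F'$ is $\tau(\soc F)$, and is zero otherwise.

By the claim, a piece is determined by its top, and also by its socle. So the extension closure of the pieces is a length category whose Ext-quiver is a union of oriented lines and cycles. The last statement follows from Theorem \ref{thm:known}(4).
\end{proof}

\section{Tubes and curves}\label{sec:curves}

\begin{definition}\label{def:curve}
We say that $\cA$ is the category of coherent sheaves on a \emph{weighted projective curve with possibly infinite weights} if it is a directed union of categories $\coh(X,w)$ as follows. The smooth projective curve $X$ is fixed, and so is a finite set containing all weighted points. Each inclusion $\coh(X,w)\subseteq\coh(X,w')$ is the standard one, as the category perpendicular to a set of exceptional simple sheaves.
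\end{definition}

The torsion sheaves at a given point then form a tube or a big tube, by Theorem \ref{thm:known}(4).

\begin{proposition}\label{prop:curves}
If $\cD$ is a directed union of derived categories of weighted curves, it has a heart as in Definition \ref{def:curve}.
\end{proposition}

\begin{proof}
We may assume that there is no largest member. Let $\cC\subset\cC'$ be two members. By \cite[Theorems D and E]{El}, $\cC$ is either a category of nilpotent quiver representations or perpendicular to an exceptional sequence of torsion sheaves. The latter holds as soon as $\cC$ contains a nonzero bundle and a period of some tube. So it holds if $\cC$ is not domestic, and also if $\cC$ and $\cC'$ are both domestic. After passing to a cofinal family we are in one of these cases. Being connected, $\cC$ is then perpendicular to a set of simple sheaves.

The weights thus increase, and we may assume that no member is tubular or elliptic. The torsion sheaves are then the $\tau$-periodic objects, so the hearts $\coh(X,w)$ are unique up to shift. They form a directed system, whose union is a heart.

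Finally, choose a member containing a line bundle $\mathcal O$ and its translate $\tau\mathcal O$ in $\cD$. At a weighted point of a larger member, $\mathcal O$ and $\tau\mathcal O$ map onto different simple sheaves. So this point is already weighted in the chosen member.
\end{proof}

We return to a connected $\cD$ with a $\tau$-invariant heart $\cA$. Let $\Lambda\subseteq\cA$ be a $\tau$-invariant exact extension-closed subcategory. Assume that it is a homogeneous tube, or that it is a Serre subcategory which is a tube or a big tube. All periods $P$ of $\Lambda$ have the same class, so $\rho_\Lambda=\chi(-,P)$ is $\tau$-invariant and vanishes on $\Lambda$.

\begin{lemma}\label{lem:tube}
Let $Y\in\cA$ be indecomposable with $Y\notin\Lambda$. Then $\Hom(\Lambda,Y)=0$ or $\Hom(Y,\Lambda)=0$. If $\rho_\Lambda(Y)=0$, then $Y$ is orthogonal to $\Lambda$.
\end{lemma}

\begin{proof}
For homogeneous tubes the first statement follows from \cite{vR2}, where it is shown that a path starting and ending in a tube stays in it.

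Let $\Lambda$ be a Serre subcategory. Let $p:Y\to S$ be a nonzero map to a simple object of $\Lambda$, and let $J\in\Lambda$ be indecomposable with top $S$. The obstruction to lifting $p$ to $J$ lies in $\Ext^1(Y,\rad J)=\Hom(J/\soc J,Y)^*$. If it is nonzero, some proper quotient $H$ of $J$ embeds in $Y$ with $p|_H\ne0$.

There is a smallest such $H$, since distinct ones give a strictly increasing chain of subspaces $\Hom(H,Y)$ of $\Hom(J,Y)$. By the same argument, $p$ lifts to this $H$. The composition $H\to Y\to H$ is then invertible, a contradiction. So $Y$ maps onto every $J$ with top $S$. Dually, if $Y$ has a simple subobject $S'\in\Lambda$, it contains every $J$ with socle $S'$. If both happen, $Y$ has endomorphisms whose images contain $S$ arbitrarily often, contradicting $\dim\End Y<\infty$.

It follows that $\Homb(Y,-)$ is concentrated in one degree on $\Lambda$, hence exact. If it vanishes on a period, it vanishes on $\Lambda$.
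\end{proof}

A block of $\cG$ is \emph{of module type} if each of its finite subsets lies in an exceptional subcategory $\cC$ of the block for which $\cA\cap\cC$ is a module category. Each object of such a block is both a subobject and a quotient of a rigid object.

\begin{lemma}\label{lem:blocks}
A block $\cH$ of $\cG$ is a tube, a big tube, of module type, or all of $\cA$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:U} we may assume that $\cH$ is a block of $\cN$, and that it is not of module type. By Proposition \ref{prop:N} it is a directed union of connected exceptional subcategories $\cC$, and $\cA\cap\cC$ is eventually not a module category. If $\cH$ is one of these, it is admissible and $\tau$-invariant, so $\cH=\cA$.

Otherwise (W3) and Theorem \ref{thm:known}(1) show that the large $\cC$ are weighted projective lines, and Proposition \ref{prop:curves} applies. They are not tubular. Their bundles lie in a single degree of $\cA$. In the domestic case this holds because $\cA\cap\cC$ is not a module category. In the wild case it holds because any two indecomposable bundles lie on a common cycle \cite{LP}. So the rank has constant sign on $\cH$, and the tubes and big tubes of $\cH$ are Serre subcategories.

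Fix such a $\cC$, and let $Y\in\cC^\perp$ be indecomposable. As $\cC$ contains a period of every tube of $\cH$, Lemma \ref{lem:tube} shows that $Y$ lies in one of these tubes or is orthogonal to all of them. Since $\cC$ and the tubes generate $\cH$, the object $Y$ lies in $\cH$ or in $\cH^\perp$. Thus $\cH$ is a direct factor of $\cA$.
\end{proof}

\begin{theorem}\label{thm:local}
Let $\cD$ be connected. Then $\cD$ is the derived category of a tube or a big tube, or a directed union of derived categories of weighted curves, or a directed union of quiver categories.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:known}(5) we may assume that $\cD$ is not directed, and hence that $\cA$ is $\tau$-invariant. The $\tau$-invariant subcategory $\cG^\perp$ has no exceptional objects. If one of its blocks is a curve, this block is admissible and equals $\cD$. So we may assume that its blocks are homogeneous tubes.

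Put $\cT=\cG\times\cG^\perp$. If $\cT=\cA$, we are done by Propositions \ref{prop:N} and \ref{prop:U} and Theorem \ref{thm:known}(1). Assume $\cT\neq\cA$. By Lemma \ref{lem:blocks}, $\cT$ is the product of a Serre subcategory $\cM$, whose blocks are of module type, and a family of tubes and big tubes. We refer to the latter as \emph{the tubes}.

Choose an indecomposable $X\in\cA\setminus\cT$ with $g=g(X)$ minimal. Then $V=\Hom(X,\tau X)$ has dimension $g\geq1$. Call an object \emph{negligible} if it is rigid or lies in $\cM$. We claim that
\begin{equation}\label{eq:neg}
\text{every $v\in V$ induces zero on $\Homb(B,X)$ for all negligible $B$.}
\end{equation}
For rigid $B$ this follows from minimality, Lemma \ref{lem:cut} and Serre duality, as $X/t_BX$ and $r_BX$ are not in $\cT$. It follows for $B\in\cM$ because $B$ is both a quotient and a subobject of a rigid object.

Let $0\neq f\in V$ have kernel $K$, image $I$ and cokernel $C$. Its cone is $Z=K[1]\oplus C$. Since $\chi(I,\tau X)=-\chi(X,I)$, we have $\chi(X,K)+\chi(C,\tau X)=2\chi(X,X)$. Both $\Hom(X,K)$ and $\Hom(C,\tau X)$ have smaller dimension than $\End X$. Hence
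\[g(K)+g(C)\le\dim\Ext^1(X,K)+\dim\Ext^1(C,\tau X)\le 2g-2 .\]
So at most one indecomposable summand $Z_0$ of $K\oplus C$ lies outside $\cT$. For each tube $\Lambda$ we have $\rho_\Lambda(Z)=0$, hence $\rho_\Lambda(Z_0)=0$. By Lemma \ref{lem:tube}, $Z_0$ is orthogonal to all the tubes.

\medskip
\emph{Case 1: $X$ is orthogonal to $\cM$.} Then $Z_0$ would lie in $\cG^\perp$, so $Z\in\cT$. If a non-homogeneous tube is not orthogonal to $X$, then by \eqref{eq:neg} it is not orthogonal to $Z$, so it contains a summand of $Z$. There are thus only finitely many such tubes $\Lambda_1,\dots,\Lambda_r$. We have $r\ge1$, since $X\notin\cG^\perp$.

On $\Lambda_i$ the exact functor $\Homb(X,-)$ is nonzero on finitely many simples $S_1,\dots,S_m$. It vanishes on objects in which none of these occurs, as one sees from the top or socle of the image of a map. Take the exceptional objects filling the arcs strictly between cyclically consecutive $S_j$. Their left perpendicular category in $\Lambda_i$ is the product of a tube $\Lambda_i'$ of rank $m$ and a directed category $\cI_i$ with $\Homb(X,\cI_i)=0$. Add to these objects $m-1$ simples of $\Lambda'_i$, and do this for each $i$.

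We obtain an exceptional sequence whose left perpendicular category $\cD'$ meets $\Lambda_i$ in the product of $\cI_i$ and a homogeneous tube, with simple object $T_i$. The projection $X'$ of $X$ to $\cD'$ differs from $X$ by objects of the $\Lambda_i'$. Every exceptional object of $\cD'$ lies in some $\cI_i$ or in a block of $\cG$ other than the $\Lambda_i$. So $X'$ and the $T_i$ lie in the subcategory of $\cD'$ orthogonal to all its exceptional objects.

We have $\chi(X',T_i)=\rho_{\Lambda_i}(X)\neq0$. By Theorem \ref{thm:known}(3), the block $\cB_i$ of this subcategory containing $T_i$ is a curve of positive genus. It is therefore a block of $\cD'$.

An indecomposable $Y$ in any other block of $\cD'$ has $\chi(Y,T_i)=0$. By Lemma \ref{lem:tube} it lies in $\Lambda_i$ or is orthogonal to it. As $\cD$ is connected, it is generated by the $\cB_i$ and the $\Lambda_i$. So $\cD$ is the directed union of admissible subcategories generated by the $\cB_i$ and finite exceptional sequences. By Theorem \ref{thm:known}(2), the blocks of these which contain a $\cB_i$ are weighted curves, and they exhaust $\cD$.

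\medskip
\emph{Case 2: $X$ is not orthogonal to $\cM$.} We derive a contradiction. By duality we may assume $\Hom(X,\cM)\neq0$.

If $\tau X$ had a largest quotient in $\cM$, the kernel $N$ would satisfy $\Hom(N,\cM)=0$ and thus $\Ext^1(\cM,N)=0$. The quotient would then split off, which is impossible. By \eqref{eq:neg}, all maps from $\tau X$ to $\cM$ factor through $C$. Hence $C\notin\cT$. So $Z_0$ is a summand of $C$, and $K\in\cT$.

Likewise, $K$ contains all subobjects of $X$ lying in $\cM$. There is thus a largest one, which splits off and is zero. So $K$ lies in the tubes, and Lemma \ref{lem:tube} gives
\begin{equation}\label{eq:K}
\Hom(X,K)=0=\Hom(X,\tau K).
\end{equation}
This holds for every nonzero $f\in V$. In particular $\tau v\circ u\neq0$ for all nonzero $u,v\in V$. By Hopf's lemma on bilinear maps without zero divisors, these products span a subspace $W\subseteq\Hom(X,\tau^2X)$ of dimension at least $2g-1$.

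We also have $\End X=k$. Otherwise take $a\neq0$ with $a^2=0$, and let $B$ be its image. Being a subobject and a quotient of $X$, it has no summand in $\cT$, so there is a nonzero map $B\to\tau B$. The composition $X\to B\to\tau B\to\tau X$ is nonzero and its kernel contains $B$. This contradicts \eqref{eq:K}.

Consider the triangle $X\xrightarrow{f}\tau X\xrightarrow{\pi}Z\xrightarrow{\delta}X[1]$. The map $\Ext^1(X,X)\to\Ext^1(X,\tau X)=k$ is onto. Together with \eqref{eq:K}, this shows that $\Homb(X,Z)$ is concentrated in degree $0$, where it has dimension $2g-2$. Applying $\Hom(-,\tau Z)$ and using \eqref{eq:K} gives an exact sequence
\[0\to\Hom(Z,\tau Z)\to\Hom(\tau X,\tau Z)\to\Hom(X,\tau Z)\to(\End Z)^* .\]
Put $\gamma=\dim\Hom(Z,\tau Z)$. The image of $W$ in $\Hom(X,\tau Z)$ has dimension at least $g-1$. So its image in $(\End Z)^*$ has dimension at least $(g-1)-(2g-2-\gamma)=\gamma-g+1$.

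The functional attached to $w\in W$ sends $a$ to the Serre trace of $\tau\pi\circ w\circ(\delta a)[-1]$. It vanishes on the identity, because $\delta\pi=0$. By \eqref{eq:neg} it vanishes on the ideal $\mathfrak n$ of maps factoring through sums of shifts of negligible objects. As $1\notin\mathfrak n$, we obtain
\begin{equation}\label{eq:count}
\dim\End Z/\mathfrak n\ \ge\ \gamma-g+2 .
\end{equation}

Write $Z=Z_0\oplus Z_1\oplus Z_2$, with $Z_1\in\cM$ and $Z_2$ the part in the tubes. We claim that $\dim\End Z_2/\mathfrak n\le\dim\Hom(Z_2,\tau Z_2)$. By Lemma \ref{lem:tube}, $K$ and $C$ meet different tubes. So it suffices to compare $\Hom(J,J')$ with $\Hom(J,\tau J')$ for indecomposables in one tube. The first space has a basis indexed by the common quotients $H$ of $J$ which are subobjects of $J'$. If $H$ is shorter than a period, the map lies in $\mathfrak n$. Otherwise, removing from the bottom of $H$ a period less one simple gives a quotient of $J$ which embeds in $\tau J'$. This proves the claim.

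As $Z_2$ is orthogonal to $Z_0\oplus Z_1$, the inequality \eqref{eq:count} now gives $\dim\End Z_0/\mathfrak n\ge g(Z_0)-g+2\ge2$. So $Z_0$ has a nilpotent endomorphism $a\notin\mathfrak n$; let $B$ be its image. Every quotient of $Z_0$ lying in $\cT$ lies in $\cM$. Hence $B\notin\cT$. Also $Z_0/B\notin\cT$, since otherwise all $a^iZ_0/a^{i+1}Z_0$ would lie in $\cM$.

For a proper quotient $Y$ of $\tau X$ we have $\Ext^1(X,Y)=\Hom(Y,\tau X)^*=0$, and $\dim\Hom(X,Y)=\dim\Ext^1(Y,\tau X)\ge g(Y)$. Applying this to $B$ and $Z_0/B$, we find
\[2g-2\ge\dim\Hom(X,Z_0)\ge g(B)+g(Z_0/B)\ge2g,\]
a contradiction.
\end{proof}

\section{Nodes}\label{sec:nodes}

In this section and the next, $\cD$ is connected and is a directed union of quiver categories, one of which is wild. The phrase ``for large $\cC$'' refers to the quiver categories $\cC\subseteq\cD$ containing a suitable finite set. Every indecomposable is interior to all large $\cC$. It is directing if and only if it is transjective in all large $\cC$.

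Fix an object $R_0$ which is regular in some wild $\cC$. A directing object $Z$ is \emph{normalized} if there are paths from $R_0[-1]$ to $Z$ and from $Z$ to $R_0$. By (W1), exactly one shift of $Z$ is normalized. Finitely many normalized objects lie in one transjective component of all large $\cC$.

\begin{definition}
The \emph{degree} of an indecomposable is the number of indecomposable summands in the middle term of its Auslander--Reiten triangle. A \emph{fork} is an object of degree $3$ for which two of these summands have degree $1$. A \emph{node} is an object of degree at least $3$ which is not a fork.
\end{definition}

On a slice, the degree is the valency of the corresponding vertex. A connected graph without nodes is of type $A$, $\tilde A$, $D$ or $\tilde D$. A connected graph with a node and at least ten vertices is wild. By (W1), nodes are directing.

\begin{observation}\label{obs:node}
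Let $\cC\subseteq\cD$ be admissible. A node $x$ of $\cC$ with $\tau x\in\cC$ is a node of $\cD$. Indeed, the middle term is the same in both categories. If one of its summands $Y$ has degree one in $\cD$, its triangle is $\tau Y\to\tau x\to Y$, which lies in $\cC$.
\end{observation}

A \emph{patch} in a quiver category is a finite set $N$ of objects in one transjective component, forming the vertices of a connected wild quiver, with the following property. The middle term of the Auslander--Reiten triangle starting in $u\in N$ has $\bigoplus_{u\to v}v\oplus\bigoplus_{v\to u}\tau^{-1}v$ as a summand. We also write $N$ for the sum of its members.

For a node $x$, take a large $\cC$ and a slice through $x$, and let $N(x)$ be the ball of radius $9$ around $x$ in this slice. It is a patch in all large $\cC$.

\begin{lemma}\label{lem:growth}
Let $N$ be a patch in a quiver category, and let $x\in N$. There are constants $c>0$ and $\theta>1$, depending only on the graph of $N$, with the following property. If $Z$ lies in the same component as $N$ and there is a path from $x$ to $\tau^nZ$ with $n\ge0$, then $\dim\Hom(N,Z)\ge c\,\theta^n$. The dual statement holds as well.
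\end{lemma}

\begin{proof}
Let $\varphi>0$ be the Perron--Frobenius vector of the graph, with eigenvalue $\mu>2$. Put $h(u,j)=\dim\Hom(\tau^{-j}u,Z)$, which vanishes for $j\gg0$. The Auslander--Reiten triangles give
\[h(u,j)+h(u,j+1)\ge\sum_{u\to v}h(v,j)+\sum_{v\to u}h(v,j+1).\]
Let $T_j=\sum_{i\ge j}\sum_u\varphi_uh(u,i)$. Multiplying by $\varphi_u$ and summing gives $2T_j\ge\mu T_j-\mu(T_j-T_{j+1})$, that is, $T_{j+1}\le(2/\mu)T_j$.

Let $m\geq n$ be maximal such that there is a path from $x$ to $\tau^mZ$. Then $h(x,m)\neq0$, so $T_0\ge(\mu/2)^m\varphi_x$. Finally, $\sum_u\varphi_uh(u,0)=T_0-T_1\ge(1-2/\mu)T_0$.
\end{proof}

\begin{corollary}\label{cor:depth}
If $x$ is a node and $Z$ is directing, both normalized, then $d(x,Z)$ and $d(Z,x)$ are greater than $-\infty$.
\end{corollary}

\begin{proof}
A path from $x$ to $\tau^nZ$ lies in all large $\cC$, so $n$ is bounded in terms of $\dim\Hom(N(x),Z)$. The other statement is dual.
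\end{proof}

\begin{lemma}\label{lem:vertex}
Let $\cM\subseteq\cD$ be a $\tau$-invariant thick subcategory with a heart $\rep Q$. Every node $y\in\cM$ is of the form $\tau^jP_v[i]$ for a vertex $v$ of $Q$.
\end{lemma}

\begin{proof}
We may assume $y\in\rep Q$. In the quiver category $\cC$ generated by a large finite set of projectives, $y$ is preprojective or preinjective, say $y=\tau_\cC^{-j}P_v$. The projectives within distance $9$ of $v$ form a patch. Only finitely many graphs can occur for this patch as $\cC$ varies. Since the stalks of $y$ are bounded, Lemma \ref{lem:growth} bounds $j$ independently of $\cC$. So $P_v=\tau^jy$ for large $\cC$. Points on thread arrows have degree two, so $v$ is a vertex. The preinjective case is dual.
\end{proof}

The next lemma shows that, although $\cD$ has no obvious projectives, a suitable perpendicular category has many.

\begin{lemma}\label{lem:perp}
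Let $\cA$ be any heart of $\cD$, and let $\cC_0\subsetneq\cD$ be a wild quiver category. There are an exceptional object $E$ and a $\tau'$-invariant thick subcategory $\cM\subseteq E^\perp$, with a heart $\rep Q$, such that:
\begin{enumerate}
\item $M\in\cM$,
\item $\cD_E=\langle\cM,E\rangle$ is $\tau$-invariant, and contains $\cC_0$ and all projectives of $\cA$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\cD$ is itself a quiver category, we will not need the lemma, but the proof below applies after choosing $\cA$ to be a module category. So enlarge $\cC_0$ to a proper quiver category $\cC$ with an interior object $K$. By (W3), $\cA\cap\cC=\md\Gamma$ for a hereditary algebra $\Gamma$. By (W2) there is a faithful, non-projective, preprojective $\Gamma$-module $E$ which is indecomposable and has $\Homb(E,K)\neq0$.

Let $\cM$ be generated by the $\tau'$-orbits of the projectives of $\cA\cap E^\perp$. Theorem \ref{thm:known}(6) applies to its blocks. If $P$ is projective in $\cA$, then $LP$ is the universal extension of copies of $E$ by $P$, and it is projective in $\cA\cap E^\perp$. Since $\Gamma$ embeds in some $E^n$, so does its universal extension $L\Gamma$, which is therefore projective as well. Thus $L\cC\subseteq\cM$.

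In particular $LK$ and $RK=\tau'L\tau^{-1}K$ lie in $\cM$, and \eqref{eq:RL} gives $M\in\cM$. By \eqref{eq:RL} again, the conditions $Y\in\cD_E$, $LY\in\cM$ and $RY\in\cM$ are equivalent. The $\tau$-invariance now follows from $R\tau=\tau'L$.
\end{proof}

From now on we apply Lemma \ref{lem:perp} only when $\cD$ is not a quiver category. In its setting, a vertex $v$ outside the support of $M$ has $\Homb(P_v,E)=\Homb(P_v,M)=0$, so $\tau P_v\in E^\perp$. By Observation \ref{obs:node},
\begin{equation}\label{eq:far}
\text{if such a $P_v$ is a node of $\cM$, then it is a node of $\cD$.}
\end{equation}

\begin{lemma}\label{lem:dynkin}
Let $\cB$ be a directed union of Dynkin quiver categories, and let $\partial\subset\cB$. Assume that in every large member, $\partial$ consists of one or both ends of a slice of type $A$, or of the end of the long arm of a slice of type $D$. Then there is a set $\cT\supseteq\partial$ meeting every large member in a slice. In type $A$ with $\partial=\{\ell\}$, we may take for $\cT$ a chain from $\ell$ to $\bS\ell$.
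\end{lemma}

\begin{proof}
In each case we describe $\cT$ by conditions which do not depend on the member.

In type $A$ with $\partial=\{\ell\}$, take all $Z$ with $\Hom(\ell,Z)\ne0$.

If $\partial=\{\ell_1,\ell_2\}$, exactly one indecomposable $Z_0$ receives nonzero maps from both. Take all $Z$ with $\Hom(\ell_i,Z)\neq0\neq\Hom(Z,Z_0)$ for some $i$.

In type $D$, the objects $Z$ with $\Hom(\ell,Z)\ne0$ include exactly one pair $Z_1,Z_2$ with no nonzero maps between them. Take those among them with $\Hom(Z,Z_1\oplus Z_2)\neq0$.
\end{proof}

The \emph{index} of a thick subcategory is the supremum of the dimensions of negative definite subspaces for the quadratic form $\chi(v,v)$ on its Grothendieck group.

\begin{theorem}\label{thm:node}
The category $\cD$ has a node.
\end{theorem}

\begin{proof}
Suppose not. Then $\cD$ is not a quiver category. Apply Lemma \ref{lem:perp} to some wild $\cC_0$. The components of $Q$ which do not meet the support of $M$ split off from $\cD_E$, and we discard them. By \eqref{eq:far}, $Q$ is a finite thread quiver with finitely many infinite unbranched rays attached.

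Choose a finite set $\Sigma$ of indecomposable projectives of $\rep Q$ such that $\langle\Sigma\rangle$ contains $M$ and $L\cC_0$, and $\Sigma^\perp\cap\cM=\cB_1\times\dots\times\cB_t$. We can arrange that each $\cB_i$ consists of the representations of either an infinite segment of a thread arrow or the remaining part of a ray. In the second case we can also arrange that the ray is attached to $\Sigma$ by a single standard arrow, along which the last member of $\Sigma$ embeds in the first projective $\ell$ of the ray.

Each $\cB_i$ is generated by an infinite, locally discrete chain of objects $P_a$ with a first and a last element. For a segment we take its projectives. For a ray we take the chain of Lemma \ref{lem:dynkin} starting in the image of $\ell$ in $\cB_i$.

The cones $P_b/P_a$ with $a<b$ are orthogonal to $\Sigma$. This is clear for a segment. For a ray, the functors $\Homb(-,P)$ with $P\in\Sigma$ are sums of shifts of $\Homb(\ell,-)^*$ on $\cB_i$, and this functor vanishes on the cones. Since $M\in\langle\Sigma\rangle$, the cones are also orthogonal to $E$.

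Put $c=|\Sigma|+1$ and $m=40(c+1)$. Let $\cC$ be generated by $E$, $\Sigma$, and the first $m+1$ and last $m+1$ members of each chain. The chosen members of the chains span a positive definite subgroup of corank $c$, so $\cC$ has index at most $c$.

The cones of consecutive chosen members of the $i$-th chain form objects $S_{i,-m},\dots,S_{i,m}$ with $\tau_\cC S_{i,j}=S_{i,j+1}$. Here $S_{i,0}=P_{v'}/P_v$ spans the gap between the two halves. All these objects are orthogonal to $\cC_0$. Proposition \ref{prop:wings}, applied to the block of $\cC$ containing $\cC_0$, gives a node $x$ of $\cC$ with $\Homb(x,S_{i,0})=0$ for all $i$.

Inside $\cD_E$, the category $\cC$ is the right perpendicular category of the objects $P_{v'}/P_a$ with $v<a<v'$. As $P_a/P_v\in\cC^\perp$, we have
\[\Homb(x,P_{v'}/P_a)=\Homb(x,S_{i,0})=0.\]
By Serre duality and the $\tau$-invariance of $\cD_E$, this gives $\tau x\in\cC$. So $x$ is a node of $\cD$ by Observation \ref{obs:node}, a contradiction.
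\end{proof}

\section{Classification by thread quivers}\label{sec:thread}

We keep the assumptions of Section \ref{sec:nodes}, and assume that $\cD$ is not a quiver category. We will choose a projective object in each $\tau$-orbit of nodes, and then fill in the threads between them.

\begin{proposition}\label{prop:anchors}
There is a compatible set $\cW$ of normalized nodes which meets the $\tau$-orbit of every normalized node, and such that each node is orthogonal to almost all members of $\cW$.
\end{proposition}

\begin{proof}
Let $x$ be a normalized node. The objects $Z$ with $d(x,Z)=0$ are the projectives of a heart, and they all receive nonzero maps from $x$. By Theorem \ref{thm:known}(6), their $\tau$-orbits generate the derived category of a connected, hence countable, thread quiver. By Lemma \ref{lem:vertex}, only countably many orbits of normalized nodes $y$ have $d(x,y)<\infty$. The same holds for $d(y,x)<\infty$.

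So the orbits fall into countable classes, at infinite distance from each other in both directions. In each class we choose representatives one at a time. Given compatible $x_1,\dots,x_n$ and a further node $y$, we need an integer $s$ with
\begin{equation}\label{eq:shift}
-d(y,x_j)\le s\le d(x_i,y)\quad\text{for all $i,j$}.
\end{equation}
It exists by Corollary \ref{cor:depth} and the triangle inequality, and we add $\tau^{-s}y$.

We obtain a compatible set meeting all the orbits. By Theorem \ref{thm:known}(6), the thick subcategory generated by all nodes has a heart $\rep Q$. By (W1), we may shift each component of $Q$ so that the nodes among its projectives are normalized. Let $\cW$ be the set of these nodes. It meets all the orbits by Lemma \ref{lem:vertex}. The finiteness property holds in $\Db\rep Q$.

If $x,y\in\cW$ had $d(x,y)<0$ in $\cD$, then $d(x,y)$ would be finite by Corollary \ref{cor:depth}. So $\Hom(x,\tau^jy)\neq0$ for some $j\ge1$, which is impossible for projectives of $\rep Q$.
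\end{proof}

Fix such a set $\cW$, and take $\cA$ to be a heart in which it is projective. Each node is also orthogonal to $N(x)$ for almost all $x\in\cW$, as one sees from the Auslander--Reiten triangles.

\begin{proposition}\label{prop:support}
Every object $Y\in\cD$ is orthogonal to almost all members of $\cW$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:perp} with $Y\in\cC_0$. Then $\cD_E$ contains all nodes. Let $Q^0$ be a finite set of vertices of $Q$ covering the supports of $M$ and $LY$.

Starting from $Q^0$, follow the edges of $Q$ in all directions, and stop at each node of $\cM$ outside $Q^0$. The other vertices met outside $Q^0$ are forks or have degree at most two. So we stop at a finite set $\cX$, and the part $Q^1$ we have visited has only finitely many branch vertices. By \eqref{eq:far}, $\cX$ consists of nodes of $\cD$.

We have $\cX^\perp\cap\cM=\cM_1\times\cM_2$, where $\cM_1$ consists of the objects supported on $Q^1$. Since $M\in\cM_1$, the object $E$ lies in $\cX^\perp$ and is orthogonal to $\cM_2$. Thus
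\[\cX^\perp\cap\cD_E=\cD_1\times\cM_2,\qquad Y\in\cD_1=\langle\cM_1,E\rangle .\]
Finite sets of projectives of $\cM_1$ generate quivers which become of type $A$ after deleting a bounded number of vertices. So $\cD_1$ has finite index.

For almost all $x\in\cW$, the patch $N(x)$ lies in $\cX^\perp\cap\cD_E$, and hence in one of the two factors. Each patch carries a class with $\chi(v,v)<0$, and any infinite family of these patches contains an infinite, pairwise orthogonal subfamily. So only finitely many lie in $\cD_1$. The others are orthogonal to $Y$.
\end{proof}

Put $\cB=\cW^\perp$. Given $Y$, choose a finite $\Sigma\subseteq\cW$ containing all $x$ with $\Homb(x,Y)\neq0$, and closed under taking subobjects in $\cW$. The left projection of $Y$ to $\Sigma^\perp$ then lies in $\cB$. The same holds dually for the right projection. So $\cB$ is admissible and $\cD=\langle\cB,\cW\rangle$. On a given object, the projections to $\cB$ and to $\Sigma^\perp$ agree for large finite $\Sigma$. As $\cA\cap\cB$ is a Serre subcategory, each block of $\cB$ is a directed union of quiver categories.

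For $\Sigma\subseteq\cW$, let $L_\Sigma$ be the left projection to $\Sigma^\perp$. Let $\partial\Sigma$ consist of the objects $L_\Sigma P$, where $P\notin\Sigma$ is an indecomposable projective of $\cA$ joined to a member of $\Sigma$ by an irreducible map.

\begin{lemma}\label{lem:lift}
Let $\Sigma\subseteq\cW$ be finite. Let $\cT\supseteq\partial\Sigma$ be a finite set which lies on a slice of $\cC\cap\Sigma^\perp$ for all large $\cC$. For $Z\in\cT$, let $\tilde Z$ be the fibre of the minimal left $\add\Sigma[1]$-approximation of $Z$. Then $\Sigma$ and the objects $\tilde Z$ form a compatible set, and $L_\Sigma\tilde Z=Z$. If $Z$ is a node of $\Sigma^\perp$, then $\tilde Z$ is a node of $\cD$.
\end{lemma}

\begin{proof}
For large $\cC$ we have $\cA\cap\cC=\md k\Delta$, and $\Sigma$ is a set of vertices of $\Delta$. The category $\cC\cap\Sigma^\perp$ corresponds to the subquiver $\Delta\setminus\Sigma$, and $\partial\Sigma$ to its projectives at the vertices adjacent to $\Sigma$.

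The slice through $\cT$ agrees with the projective slice at these vertices. So it is obtained from the projective slice by reflections at vertices not adjacent to $\Sigma$. These are also reflections of $\Delta$, and they commute with $L_\Sigma$. We obtain a slice of $\cC$ containing $\Sigma$, whose other members are sent by $L_\Sigma$ to the given slice.

The member over $Z$ is indecomposable, is an extension of $Z$ by an object of $\add\Sigma$, and has no extensions with $\Sigma$. So it is $\tilde Z$, whatever $\cC$ is. Both statements follow, since $\Delta\setminus\Sigma$ is a full subgraph of $\Delta$.
\end{proof}

\begin{proposition}\label{prop:nowild}
The category $\cB$ contains no wild quiver category.
\end{proposition}

\begin{proof}
Otherwise $\cB$ has a node $y$, by Theorem \ref{thm:node}; let $N\subset\cB$ be its patch. Choose a finite $\Sigma\subseteq\cW$ so large that the Auslander--Reiten triangles of $\cB$ near $y$ are also those of $\Sigma^\perp$. Then $y$ is a node of $\Sigma^\perp$ with patch $N$, and the Serre functor $\bS_\Sigma$ of $\Sigma^\perp$ maps $N$ into $\cB$.

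As in \eqref{eq:shift}, some shift $y'$ of an object in the orbit of $y$ in $\Sigma^\perp$ is compatible with the finite set $\partial\Sigma$. By Lemma \ref{lem:lift}, $\tilde y'$ is a node of $\cD$. Up to shift, its orbit contains some $x\in\cW$.

For large $\cC$, the objects $x$ and $\tilde y'$ correspond to the same vertex of $\Delta\setminus\Sigma$. So a shift of $L_\Sigma x$ lies in the orbit of $y$ in $\cC\cap\Sigma^\perp$. By Lemma \ref{lem:growth} or its dual, $L_\Sigma x$ is not orthogonal to $N$. However, $\Homb(L_\Sigma x,N)=\Homb(x,N)=0$, and $\Homb(N,L_\Sigma x)$ is dual to $\Homb(x,\bS_\Sigma N)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $\cB'$ be a block of $\cB$, and put $\partial=\cB'\cap\partial\cW$. If $\cB'$ is a quiver category, let $\cT_{\cB'}$ be the set of indecomposable projectives of $\cA\cap\cB'$.

Suppose that it is not. Take finitely many members of $\partial$ and a large $\cC$, with $\cA\cap\cC=\md k\Delta$. These members are projectives of a connected full subquiver $\Delta'\subset\Delta$ which lies in $\cB'$ and has at least ten vertices. By Proposition \ref{prop:nowild}, $\Delta'$ is Dynkin or Euclidean.

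Let $u$ be the vertex of one of the chosen members. It is adjacent to a node $x\in\cW$. The vertices of $\Delta'$ near $u$ are interior projectives outside $\cW$, so they are not nodes of $\Delta$. If $u$ had degree at least two in $\Delta'$, it would be a fork of $\Delta$, and $\Delta'$ would be $A_3$. If the neighbor of $u$ in $\Delta'$ had degree at least three, it would be a fork of $\Delta$ whose two leaves differ from $u$, and $\Delta'$ would be $D_4$.

Hence $\Delta'$ is of type $A$ with $u$ an end, or of type $D$ with $u$ the end of the long arm. So $|\partial|\le2$, and Lemma \ref{lem:dynkin} provides a generating set $\cT_{\cB'}\supseteq\partial$.

In both cases $\partial$ is finite, so only finitely many $x\in\cW$ have a projective neighbor which projects into $\cB'$. For any other $x\in\cW$, the simple top $S_x$ is orthogonal to $\cB'$. This is seen from its minimal projective and injective resolutions. By Proposition \ref{prop:support}, every object of $\cA$ is a finite extension of objects of $\cB$ and simples $S_x$. So $\cB'$ is a block of $\Sigma^\perp$, with $\cB'\cap\partial\Sigma=\partial$, for all large finite $\Sigma\subseteq\cW$.

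For $Z\in\cT_{\cB'}$, the object $\tilde Z$ of Lemma \ref{lem:lift} is the same for all large $\Sigma$, by Proposition \ref{prop:support}. Let $\mathcal Q$ consist of $\cW$ and all the objects $\tilde Z$, for all blocks $\cB'$. By Lemma \ref{lem:lift}, each finite subset of $\mathcal Q$ is compatible, so $\mathcal Q$ is projective in some heart. It generates $\cW$ and $\cB$, and hence $\cD$. This heart therefore has enough projectives, and it is $\rep Q$ for a strongly locally finite thread quiver $Q$ by the main theorem of \cite{BvR1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Theorem \ref{thm:local} and Proposition \ref{prop:curves}, we may assume that $\cD$ is a directed union of quiver categories. If they are all Dynkin, then $\cD$ is directed and Theorem \ref{thm:known}(5) applies. If some are Euclidean and none is wild, then $\cD$ is a directed union of weighted projective lines, and Proposition \ref{prop:curves} applies. The remaining case is Theorem \ref{thm:B}.
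\end{proof}

\appendix
\section{Long wings in wild quivers}

The following statement about finite quivers was used in the proof of Theorem \ref{thm:node}.

\begin{proposition}\label{prop:wings}
Let $\cC$ be a wild quiver category of index at most $c$, and put $m=40(c+1)$. Let $S_{i,j}$, for $1\le i\le t$ and $|j|\le m$, be exceptional objects such that:
\begin{enumerate}
\item $\tau S_{i,j}=S_{i,j+1}$ for $j<m$,
\item $\Homb(S_{i,j},S_{i',j'})=0$ unless $i'=i$ and $j'\in\{j,j+1\}$,
\item all $S_{i,j}$ are orthogonal to some wild quiver subcategory of $\cC$.
\end{enumerate}
Then $\cC$ has a node $x$ with $\Homb(x,S_{i,0})=0$ for all $i$.
\end{proposition}

\begin{proof}
We may assume $t\geq1$. All constructions are made for each $i$, and we drop $i$ from the notation. Choose a $\tau$-invariant heart $\cH$ of $\cC$, and shift the $S_j$ into it.

For a set $\Omega\subseteq[-m,m-1]$ of \emph{cuts}, let $\cC_\Omega$ be the right perpendicular category of the $S_j$ with $j\in[-m,m-1]\setminus\Omega$. Cutting the sequence $S_{-m},\dots,S_m$ between $S_j$ and $S_{j+1}$ for each $j\in\Omega$ divides it into \emph{pieces}. We regard each piece as an indecomposable iterated extension of its members. The pieces lie in $\cC_\Omega$.

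\medskip
\emph{Step 1.} Let $\Omega=\{-2,-1,0,1\}$. We show that $S_{-1},S_0,S_1$ are simple in $\cH\cap\cC_\Omega$.

Let $K$ be a proper nonzero subobject of one of them. For $j\notin\Omega$ we have $\Ext^1(S_j,K)=0$, so $\Hom(K,S_{j+1})=0$. Renumber so that $K\subset S_0$. Throughout this step, indices are at most $m-3$ in absolute value.

The numbers $x_n=\dim\Hom(K,S_n)$ vanish for $|n|\ge4$, and $\xi=\sum_nx_n\ge1$. The group $\Ext^1(K,S_n)$ is a quotient of $\Ext^1(S_0,S_n)$, and $\Ext^1(K,S_1)=\Hom(S_0,K)^*=0$. Hence
\[\chi(K,S_n)=x_n,\qquad\chi(S_n,K)=-x_{n+1}.\]
Put $K_n=\tau^nK\subset S_n$ and $a_n=\chi(K,K_n)$. Then $a_n\le x_n$ and $a_n=-a_{1-n}$. So $a_n=0$ unless $-3\le n\le4$.

Let $u=\sum_{n=1}^{11}[K_n]$. Let $v=\sum_nt_n[S_n]$, where $t_n$ rises in steps of one from $t_{-3}=0$ to $t_{14}=17$, falls in steps of one to $t_{31}=0$, and is zero elsewhere. Then
\begin{align*}
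\chi(u,u)&=\sum_n(11-|n|)a_n=\sum_{n\le0}a_n\le\xi,\\
\chi(v,v)&=\tfrac12\sum_n(t_n-t_{n-1})^2=17,\\
\chi(u,v)+\chi(v,u)&=\sum_{q=1}^{11}\sum_nx_n(t_{q+n}-t_{q+n-1})=11\xi .
\end{align*}
So $w=2u-\xi v$ satisfies $\chi(w,w)\le4\xi-22\xi^2+17\xi^2<0$. The classes $\tau^{40s}w$ for $0\le s\le c$ are pairwise orthogonal. This contradicts the bound on the index.

\medskip
\emph{Step 2.} By (W3), $\cH\cap\cC_\Omega$ is the module category of a quiver, and by (3) this quiver has a wild component. The simple object $S_0$ has the simple translates $S_{\pm1}$, so its vertex has valency two. Let $y$ be the projective at a node of a wild component. Then $\Homb(y,S_0)=0$, for every $i$.

\medskip
\emph{Step 3.} We now move the cuts. Suppose $j\in\Omega$ and $j+1\notin\Omega$, and let $\Omega'$ be obtained by replacing $j$ with $j+1$. In $\cC_{\Omega\cup\Omega'}$, the piece $T$ ending in $S_j$ has translate $S_{j+1}$. So in this category $\cC_\Omega=S_{j+1}^\perp$ and $\cC_{\Omega'}=T^\perp={}^\perp S_{j+1}$. Mutation through $S_{j+1}$ is an equivalence between these two categories. It matches their pieces in order, and it fixes the pieces belonging to the other values of $i$.

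Repeating this, we obtain an equivalence $\cC_\Omega\cong\cC_{\Omega'}$ for $\Omega'=\{-m,-m+1,m-2,m-1\}$. It sends $S_0$ to the middle piece $J$, which is composed of $S_{-m+2},\dots,S_{m-2}$. The image $x$ of $y$ is a node of $\cC_{\Omega'}$ with $\Homb(x,J)=0$.

Since $x\in\cC_{\Omega'}$, Serre duality gives $\Homb(x,S_j)=0$ for $-m+2<j\le m-2$. As $\Homb(x,J)=0$, this also holds for $j=-m+2$. In particular $\Homb(x,S_0)=0$, and $\tau x\in\cC_{\Omega'}$. By Observation \ref{obs:node}, $x$ is a node of $\cC$.
\end{proof}

\begin{thebibliography}{BvR2}
\bibitem[BvR1]{BvR1} C.~F. Berg and A.-C. van Roosmalen, \emph{Representations of thread quivers}, Proc. London Math. Soc. \textbf{108} (2014), arXiv:1003.1317.
\bibitem[BvR2]{BvR2} C.~F. Berg and A.-C. van Roosmalen, \emph{Hereditary categories with Serre duality which are generated by preprojectives}, J. Algebra \textbf{335} (2011), arXiv:1004.1653.
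\bibitem[El]{El} A.~Elagin, \emph{Thick subcategories on weighted projective curves and nilpotent representations of quivers}, arXiv:2407.01207.
\bibitem[Ha]{Ha} D.~Happel, \emph{A characterization of hereditary categories with tilting object}, Invent. Math. \textbf{144} (2001).
\bibitem[HRe]{HRe} D.~Happel and I.~Reiten, \emph{Hereditary categories with tilting object}, Math. Z. \textbf{232} (1999).
\bibitem[HR]{HR} D.~Happel and C.~M. Ringel, \emph{Tilted algebras}, Trans. Amer. Math. Soc. \textbf{274} (1982).
\bibitem[Ke]{Ke} O.~Kerner, \emph{Representations of wild quivers}, in: Representation theory of algebras and related topics, CMS Conf. Proc. \textbf{19} (1996).
\bibitem[LP]{LP} H.~Lenzing and J.~A. de la Pe\~na, \emph{Wild canonical algebras}, Math. Z. \textbf{224} (1997).
\bibitem[Mu]{Mu} S.~Mukai, \emph{On the moduli space of bundles on K3 surfaces I}, in: Vector bundles on algebraic varieties (Bombay, 1984), 1987.
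\bibitem[Re]{Re} I.~Reiten, \emph{Hereditary abelian categories and almost split sequences}, in: Representations of algebras, Beijing Normal Univ. Press, 2002.
\bibitem[RV]{RV} I.~Reiten and M.~Van den Bergh, \emph{Noetherian hereditary abelian categories satisfying Serre duality}, J. Amer. Math. Soc. \textbf{15} (2002).
\bibitem[Ri]{Ri} C.~M. Ringel, \emph{The diamond category of a locally discrete ordered set}, in: Representations of algebras, Beijing Normal Univ. Press, 2002.
\bibitem[vR1]{vR1} A.-C. van Roosmalen, \emph{Classification of abelian hereditary directed categories satisfying Serre duality}, Trans. Amer. Math. Soc. \textbf{360} (2008).
\bibitem[vR2]{vR2} A.-C. van Roosmalen, \emph{Abelian hereditary fractionally Calabi--Yau categories}, Int. Math. Res. Not. (2012).
\bibitem[vR3]{vR3} A.-C. van Roosmalen, \emph{Hereditary uniserial categories with Serre duality}, Algebr. Represent. Theory \textbf{15} (2012), arXiv:1011.6077.
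\bibitem[vR4]{vR4} A.-C. van Roosmalen, \emph{Numerically finite hereditary categories with Serre duality}, Trans. Amer. Math. Soc. \textbf{368} (2016), arXiv:1304.0257.
\end{thebibliography}

\end{document}
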